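\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand\cO{\mathcal{O}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\bC{\mathbf{C}}
\newcommand\bP{\mathbf{P}}
\newcommand\bQ{\mathbf{Q}}
\newcommand\bR{\mathbf{R}}
\newcommand\bZ{\mathbf{Z}}
\renewcommand\b{\beta}
\newcommand\ext{\mathrm{Ext}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\nef{\mathrm{Nef}}
\newcommand\NE{\overline{NE}}
\newcommand\qed{\hfill QED\medskip}
\newcommand\pf{\noindent{\em Proof.\/} }

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\begin{document}
\begin{center}
Genus zero Gopakumar-Vafa invariants and the cone of curves
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
{\bf Abstract.} For a Calabi-Yau threefold with nonzero Euler number
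and $b_2\ge3$, very general in its moduli, the classes with nonzero
genus zero Gopakumar-Vafa invariant are shown to generate the closed
cone of curves. The genus zero invariants therefore determine the
K\"ahler cone. When the exceptional divisors are normal, they also
determine the movable cone.

\section{Introduction.}

Let $X$ be a Calabi-Yau threefold. Katz \cite{katz} defined integers
$n_\b$ by counting stable sheaves of dimension~1 on $X$, and
conjectured that they give the genus~0 Gromov-Witten invariants by
\begin{equation}\label{cover}
N_\b=\sum_{k\mid\b}\frac{n_{\b/k}}{k^3}.
\end{equation}
He proved this for contractible curves, whose nonzero invariants are
positive. The general case is now known, by Toda's wall-crossing
formula \cite{toda1}, Pardon's proof of the MNOP conjecture
\cite{pardon}, and \cite{ip,diw}.

The identity (\ref{cover}) does not say that any $n_\b$ is nonzero.
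Mirror symmetry predicts that there are enough nonzero invariants to
cut out the K\"ahler cone, and this prediction is used in physics to
reconstruct the K\"ahler moduli space from the $n_\b$ \cite{ghmmr}.
Wilson \cite{w1,w3} treated the walls which come from birational
contractions. The rest of the boundary lies in the cubic hypersurface
$D^3=0$. A priori it could be curved, contain no rational class, and be
unrelated to any curve on $X$. For this reason even the existence of a
rational curve has required further hypotheses, such as $b_2>13$
\cite{hbw} or the existence of a nonzero nef divisor which is not ample
\cite{oguiso,df,ls}. The recent proof of the cone conjecture for
rationally connected pairs \cite{xu} does not apply to $X$.

In this note we prove the prediction when $e(X)\ne0$ and $b_2(X)\ge3$,
without assuming the cone conjecture. The new step concerns irrational
points of the cubic boundary. We approximate such a point by ample
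divisors $L$ for which $c_2\cdot L$ is comparable to $L^3$. These have
too many sections for their volume, so their Seshadri constants are
bounded, and this forces $X$ to have a fibration.

In Section~\ref{sec:def} we recall the invariants and state the results
(Theorems~\ref{main} and~\ref{movable}). In Section~\ref{sec:contract}
we show that the curves contracted by a birational morphism or by a
genus one fibration carry nonzero invariants. In
Section~\ref{sec:cubic} we show that these curves generate the cone of
curves (Proposition~\ref{cone}). Three computations on exceptional
divisors are left to the Appendix.

\medskip
For us a Calabi-Yau threefold is a smooth complex projective threefold
with $K_X$ trivial and $H^1(\cO_X)=0$. Thus $H^2(X,\bR)$ is spanned by
divisors. Classes of curves and divisors are taken modulo torsion, and
$e$ is the topological Euler number.

\section{The invariants and the cone.}
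\label{sec:def}

Let $S(X,\b)$ be the projective moduli scheme of stable sheaves $F$ of
dimension~1 with $[F]=\b$ and $\chi(F)=1$. Since $\chi(F)=1$, stability
means that
\begin{equation}\label{stab}
\chi(Q)\ge1\quad\mbox{for every nonzero quotient $Q$ of $F$},
\end{equation}
so no polarization is involved \cite{mt}. The invariant of \cite{katz}
is $n_\b=\deg[S(X,\b)]^{\mathrm{vir}}$. It is deformation invariant
\cite{thomas}. We use three further facts.

\begin{description}
\item{a.} The invariant $n_\b$ is the Euler number of $S(X,\b)$
weighted by the function $\nu$ of \cite{behrend}. This function depends
only on the scheme, is positive at isolated points, and is multiplied
by $(-1)^r$ under smooth pullback of relative dimension $r$.
\item{b.} A flop does not change $n_\b$ if $\b$ is not proportional to
the flopping curves (\cite{toda2}, or \cite{lr} and (\ref{cover})). It
also preserves smoothness, the Betti numbers, and the rational Hodge
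structure on $H^3$ \cite{kollar}.
\item{c.} Let $F\in S(X,\b)$, and suppose that $H^1(\cO_Z)=0$ for all
subschemes $Z$ of its scheme-theoretic support. A nonzero section of
$F$ has image $\cO_Z$ with $\chi(\cO_Z)\ge1$, so $F=\cO_Z$. Near this
point $S(X,\b)$ is the Hilbert scheme \cite[\S3.2]{katz}.
\end{description}

\begin{defn}
A {\em BPS class\/} is a class $\b$ with $n_\b\ne0$. We call $X$
{\em general\/} if $H^{2,1}\oplus H^{1,2}$ contains no nonzero rational
class.
\end{defn}

A very general deformation of any $X$ is general. Indeed, a rational
class which stays orthogonal to $H^{3,0}$ under all deformations is
orthogonal to $H^{3,0}\oplus H^{2,1}$, and so is zero.

\begin{thm}\label{main}
Let $X$ be a general Calabi-Yau threefold with $e(X)\ne0$ and
$b_2(X)\ge3$. Then $\NE(X)$ is the closed convex cone generated by the
BPS classes. Equivalently, $D\in H^2(X,\bR)$ is nef if and only if
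$D\cdot\b\ge0$ whenever $n_\b\ne0$.
\end{thm}

\begin{cor}\label{rational}
Let $X$ be any Calabi-Yau threefold with $e(X)\ne0$ and $b_2(X)\ge3$.
Then the BPS classes span $H_2(X,\bQ)$, and $\NE(X)$ is the closed
convex cone generated by rational curves.
\end{cor}

Within the big cone, $\nef(X)$ is locally rational polyhedral, and its
facets correspond to birational contractions of relative Picard
number~1 \cite{kawamata,w1}. We call these contractions {\em
primitive\/}, and the rays of $\NE(X)$ which they contract {\em
birational rays\/}. The next statement is the description of the
extended K\"ahler cone proposed in \cite{ghmmr}.

\begin{thm}\label{movable}
Let $X$ be as in Theorem~\ref{main}. Suppose that every primitive
divisorial contraction of a minimal model of $X$ has a normal
exceptional divisor. Then the closed movable cone of $X$ is the closure
of
\[
\{D\mid D\cdot\b\ge0\mbox{ for all but finitely many BPS classes }\b\}.
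\]
In particular, there are infinitely many BPS classes.
\end{thm}

\section{Contractible curves.}
\label{sec:contract}

\subsection{Birational contractions.}

Part (i) of the next proposition is due to Wilson for Gromov-Witten
invariants \cite{w3}. We give a proof with sheaves. It does not assume
that the image of an exceptional divisor is smooth, a point which has
been questioned in \cite{schoen}.

\begin{prop}\label{birat}
Let $X$ be general, and let $g:X\to Y$ contract a birational ray $R$.
\begin{description}
\item{i.} The ray $R$ contains a BPS class.
\item{ii.} If $g$ is small, then $R$ contains only finitely many BPS
classes.
\item{iii.} If $g$ has a normal exceptional divisor and $D\cdot R<0$,
then $D$ is negative on infinitely many BPS classes.
\end{description}
\end{prop}

\pf Part (iii), and part (i) when a divisor is contracted to a point,
are proved in the Appendix. So suppose that the fibers of $g$ have
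dimension at most~1.

Let $Z_y$ be a scheme-theoretic fiber of dimension~1. Since
$R^1g_*\cO_X=0$, all subschemes $Z$ of $Z_y$ have $H^1(\cO_Z)=0$. The
ideal of $Z_y$ is relatively globally generated, so its $R^1g_*$
vanishes and $h^0(\cO_{Z_y})=1$. Thus $\cO_{Z_y}$ is stable by
(\ref{stab}). Conversely, a stable sheaf with class in $R$ is simple,
so it is a module over some $\cO_{Z_y}$. By (c) it is $\cO_Z$ with
$Z\subset Z_y$, and there are only finitely many such $Z$ for given
$y$ if $Z_y$ is reduced.

Take a fiber $Z_y$ of maximal degree. The stable sheaves of class
$[Z_y]$ are then exactly the structure sheaves of the fibers of maximal
degree. If there are finitely many of these, then $n_{[Z_y]}>0$ by (a).
There are no stable sheaves of larger degree on $R$. This proves (i)
and (ii) for small $g$.

It remains to treat the case where $g$ contracts a prime divisor $E$ to
a curve $C$ and the general fiber has maximal degree. The transverse
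singularity along $C$ is $A_1$ or $A_2$, because monodromy is
transitive on its Dynkin diagram. So the general fiber $f$ has
$E\cdot f=-2$. Each $Z_y$ contains a limit of general fibers, hence
also has class $f$. It follows that $M=S(X,f)$ is homeomorphic to $C$.

We claim that $M$ is smooth. Each $Z=Z_y$ is a pure curve of arithmetic
genus~0 and of degree~2 for the ample bundle $\cO_Z(-E)$. So it is a
conic, and is a local complete intersection. Its conormal bundle $N^*$
is globally generated and $h^0(\cO_Z)=1$. Two independent sections of
$N$ would therefore give a surjection $N^*\to\cO_Z^2$. This is
impossible since $\det N=\omega_Z$ is nontrivial. Thus $M$ is a smooth
curve, and $n_f=-e(M)$.

Finally, consider the composition
\begin{equation}\label{gysin}
H^1(M,\bQ)\to H^1(E,\bQ)\to H^3(X,\bQ)
\end{equation}
of pullback and Gysin map. Up to sign it multiplies the intersection
form by $E\cdot f=-2$, so it is injective. Its image lies in
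$H^{2,1}\oplus H^{1,2}$. Since $X$ is general, $M\simeq\bP^1$ and
$n_f=-2$. \qed

\subsection{Genus one fibrations.}

By an {\em elliptic class\/} we mean the class of the general fiber of
a dominant rational map from $X$ to a surface which has connected
fibers and is a proper morphism over a dense open subset of the
surface. This fiber has genus~1.

For special fibrations the following formula is well known; see
\cite{toda1}.

\begin{prop}\label{elliptic}
If $f$ is an elliptic class, then $n_{kf}=-e(X)$ for all $k\ge1$.
\end{prop}

\pf Let $M$ be the strict transform of a very ample divisor on the
surface. It becomes nef after flopping curves in its base locus, and
these miss the general fiber. It is then semiample by log abundance
\cite{kmm}. By (b), we may therefore assume that $f$ is the fiber class
of a morphism $X\to B$.

The space $S(X,kf)$ is fine, and each of its sheaves is supported on a
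fiber. Let $Y$ be the closure of the locus of stable bundles of rank
$k$ and degree~1 on smooth fibers. It is an irreducible threefold,
parametrizing sheaves $P_y$. For $y\ne y'$ we have
$\Hom(P_y,P_{y'})=0$, and all $\ext^i(P_y,P_{y'})$ vanish unless $y$
and $y'$ lie over the same point of $B$. Only finitely many fibers of
$Y$ over $B$ have dimension~2, so such pairs form a set of dimension at
most $4=\dim X+1$. Under these conditions the criterion of Bridgeland
and Maciocia \cite[\S6]{bm} says that $Y$ is smooth and that the
universal sheaf defines an equivalence $\Phi:D^b(Y)\to D^b(X)$.

Suppose that $G\in S(X,kf)$ is not in $Y$. By stability and Serre
duality, $\ext^i(G,P_y)=0$ for all $y$ unless $i=1,2$. So
$\Phi^{-1}G$ is a two-term complex of vector bundles. It is generically
exact and nonzero, so its first Chern class is nonzero. But it has the
Chern character of a point, a contradiction.

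The tangent spaces of $S(X,kf)$ are
$\ext^1(\cO_y,\cO_y)\simeq\bC^3$, so $S(X,kf)=Y$ as a scheme. Hence
$n_{kf}=-e(Y)$. Finally $e(Y)=e(X)$, since $\Phi$ induces isomorphisms
on even and on odd cohomology. \qed

\section{The cubic boundary.}
\label{sec:cubic}

In this section $e(X)\ne0$, but $X$ need not be general. We prove

\begin{prop}\label{cone}
If $b_2(X)\ge3$, then $\NE(X)$ is the closed convex cone generated by
the birational rays and the elliptic classes.
\end{prop}

Fix an ample divisor $A$. By Yau's theorem, $\Omega^1_X$ and
$\Omega^2_X$ are semistable for every polarization, and $c_2=c_2(X)$ is
nonnegative on $\nef(X)$. Also $c_2\ne0$, since otherwise $X$ would be
covered by a torus and $e(X)$ would vanish.

By a {\em cubic patch\/} we mean a nonempty open subset $U$ of
$\partial\nef(X)$, invariant under scaling, on which $D^3=0$ and
$D^2\ne0\in H^4(X,\bR)$. Near $D\in U$ the hypersurface $x^3=0$ is
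smooth and coincides with $U$, and the ample cone is the side $x^3>0$.
A pseudoeffective class $x$ near $D$ is nef, for otherwise $U$ would
contain a big class $x+sA$ with $s>0$.

\subsection{Rational classes.}

Let $D$ be a divisor in a cubic patch with $c_2\cdot D>0$. Then
$\chi(\cO(D))>0$ and $H^2(\cO(D))=0$ by Kawamata-Viehweg vanishing. So
$D$ is effective, hence semiample \cite{kmm}, and it vanishes on an
elliptic class \cite{oguiso,w2}. When $c_2\cdot D=0$ we use twisted
differential forms, following \cite{w2,lop}.

\begin{lem}\label{flat}
Suppose that a cubic patch $U$ lies in the hyperplane $\Pi=c_2^\perp$.
Then $U$ contains a semiample divisor. It defines a genus one fibration
whose fiber class vanishes on $\Pi$.
\end{lem}

\pf Choose a divisor $D\in U$. Then $\Pi$ is the tangent hyperplane
$D^2\cdot x=0$.

First, $D$ is not numerically trivial on any surface $G$. Otherwise
$G\in\Pi$, and every class in $\Pi$ is numerically trivial on $G$,
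because $D$ is interior to a facet. Then $G^2A=GDA=0$ while $D^2A>0$,
contradicting the Hodge index theorem.

A one-parameter family of irreducible curves of $D$-degree~0 through a
fixed point would sweep out such a surface. So every family of
irreducible curves of $D$-degree~0 has dimension at most~2. A curve
imposes at least three conditions on twice a very ample divisor. Hence
a very general member $H$ of such a system contains none of these
curves, and $D|_H$ is ample.

By Fujita vanishing, $\Omega^p_X(mD+jH)|_H$ has no higher cohomology
for $m\gg0$ and all $j\ge0$. So $H^2(\Omega^p_X(mD+jH))$ is independent
of $j\ge0$, and therefore vanishes. As $D^3=c_2\cdot D=0$, Riemann-Roch
gives
\[
\chi(\Omega^1_X(mD))=-e(X)/2,\qquad\chi(\Omega^2_X(mD))=e(X)/2.
\]
Thus for one of $p=1,2$ there are nonzero maps
$\cO(-mD)\to\Omega^p_X$ for all $m\gg0$.

The saturated subsheaf $\cG$ generated by their images for $m\ge m_0$
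is independent of $m_0\gg0$. Taking wedge products, we see that
$N=c_1(\cG)+mD$ is effective for arbitrarily large $m$. Hence
$c_1(\cG)\cdot D^2\ge0$, and semistability forces $c_1(\cG)\in\Pi$. So
$N\in U$ for large $m$. Being nef and effective, $N$ is semiample. Its
fiber class is proportional to $N^2$. \qed

\subsection{Irrational classes.}

Diophantine approximation was first applied to the cubic boundary in
\cite{hbw,w2}. We need only an approximation of Dirichlet type, with an
unspecified constant. We write $a_i\asymp b_i$ if $a_i/b_i$ is bounded
above and below by positive constants.

\begin{lem}\label{approx}
Let $U$ be a cubic patch with no rational class, and let $D\in U$ lie
on no rational hyperplane. Then there are ample divisors $L_i$ and real
numbers $t_i\to\infty$ with $L_i/t_i\to D$ and $L_i^3\asymp t_i$.
\end{lem}

\pf Choose a complement $W$ to $D$ in the hyperplane $D^2\cdot x=0$,
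and write $x=tD+sA+w$ with $w\in W$. Then
\begin{equation}\label{cube}
x^3=3t\left(ts\,D^2A+D(sA+w)^2\right)+(sA+w)^3.
\end{equation}
Let $\Lambda_T$ be the image of the lattice of divisor classes under
$(t,s,w)\mapsto(t/T,Ts,w)$. Its covolume is independent of $T$.

Suppose first that the shortest nonzero vector of $\Lambda_T$ stays
away from~0 along a sequence $T_i\to\infty$. Then there is an $r$ such
that every ball of radius $r$ meets every $\Lambda_{T_i}$. The open
cone
\[
t>0,\qquad ts\,D^2A+Dw^2>0
\]
contains a closed ball of radius $r$. We get divisors
$L_i=(t_i,s_i,w_i)$ with $t_i\asymp T_i$, with $T_is_i$ and $w_i$
bounded, and with $L_i^3\asymp t_i$ by (\ref{cube}). They are ample for
large $i$, since $L_i/t_i\to D$ and $L_i^3>0$.

Otherwise there are nonzero divisors $v_i=(t_i,s_i,w_i)$ with
$t_i\ge0$ such that $s_i$, $t_is_i$ and $w_i$ tend to~0. Then
$t_i\to\infty$, since the ray of $D$ is irrational. By (\ref{cube}) we
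have $v_i^3=o(t_i)$. As $c_2\cdot D>0$, this gives $\chi(\cO(v_i))>0$
for large $i$.

Let $H$ be a smooth very ample surface. The class $D$ is positive on
every curve and $D^2H>0$, so $D|_H$ is ample by the Nakai criterion for
real classes \cite{cp}. Hence $v_i|_H$ is ample for large $i$. Kodaira
vanishing on $H$ shows that $H^2(\cO(v_i+jH))$ is independent of
$j\ge0$, so it is zero. Thus $v_i$ is effective, and therefore nef. It
is ample because $U$ has no rational class. Now take $L_i=k_iv_i$ with
$k_i=\lceil(t_i/v_i^3)^{1/2}\rceil$, and replace $t_i$ by $k_it_i$.
\qed

The next lemma is the reason that the constants in Lemma~\ref{approx}
do not matter. Let $\epsilon(L,x)$ denote the Seshadri constant.

\begin{lem}\label{okounkov}
If $L$ is an ample divisor and $x\in X$, then
\[
1+\frac{c_2\cdot L}{2L^3}\le\left(1+\frac3{\epsilon(L,x)}\right)^3.
\]
\end{lem}

\pf Choose local coordinates at $x$. Assign to each section the
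exponent of its lowest monomial in the graded lexicographic order. The
resulting Okounkov body $\Delta\subset\bR^3$ is convex, has volume
$L^3/6$, and contains at least $h^0(L)$ lattice points \cite{lm}.

If $s<\epsilon=\epsilon(L,x)$, then $mL$ separates
$\lfloor ms\rfloor$-jets at $x$ for large $m$. So $\Delta$ contains
$\epsilon\Sigma$, where $\Sigma$ is the standard simplex. Hence
$[0,1]^3\subset3\Sigma\subset(3/\epsilon)\Delta$, and
\[
\frac{L^3}6+\frac{c_2\cdot L}{12}=h^0(L)\le
\mathrm{vol}\left(\Delta+[0,1]^3\right)\le
\left(1+\frac3\epsilon\right)^3\frac{L^3}6.
\]
\qed

That small Seshadri constants come from fibrations was discovered by
Nakamaye and by Hwang and Keum \cite{hk}; see also \cite{ai}. We need
the following version.

\begin{lem}\label{seshadri}
Fix a positive integer $K$. Let $L$ be an ample divisor with
$\epsilon(L,x)<K$ for all $x$. If $L^3$ is large enough in terms of
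$K$, then either $X$ has a surjective morphism to $\bP^1$, or there is
an elliptic class $f$ with $L\cdot f<K$.
\end{lem}

\pf Let $B_x(t)$ be the common zero set of all sections of all $mL$
which vanish to order greater than $mt$ at $x$. We use the
differentiation lemma of \cite[Proposition~2.3]{ekl}, in the form given
in \cite[Lemma~1.3]{nakamaye} and \cite[\S3]{ai}:

\begin{quote}
If $x$ is very general and $V\subset B_x(t)$ is an irreducible
subvariety through $x$, then a section of $mL$ vanishing to order
$j>mt$ at $x$ vanishes to order at least $j-mt$ along $V$.
\end{quote}

Put $t=2K$. Suppose first that $B_x(t)$ contains a prime divisor $S$
through some very general $x$. Let $\mu$ be the largest number for
which $L-\mu S$ is pseudoeffective. A nonzero section of $mL$ then has
order $j\le m(t+\mu)$ at $x$. For each $j$, the leading forms of these
sections are divisible by a fixed form of degree at least $j-mt$. So
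\[
h^0(mL)\le\left(m(t+\mu)+1\right)\binom{mt+2}2,
\]
and $L^3\le3t^2(t+\mu)$. Since $x$ is very general and $H^1(\cO_X)=0$,
the divisor $S$ moves in a linear system. So $S^2$ is effective or
zero, and $L\cdot S$ is nonnegative on effective divisors. Therefore
\[
0\le LS^2\le L^2S/\mu\le L^3/\mu^2<1
\]
when $L^3$ is large. Thus $S^2=0$, and a pencil in $|S|$ containing $S$
has no base points.

Now suppose that for very general $x$ the set $B_x(2K)$ contains no
surface through $x$. Call an irreducible curve $C$ {\em small at $y$\/}
if $L\cdot C<K\,\mathrm{mult}_yC$. Such a curve exists for every $y$,
and it lies in $B_y(K)$. Let $C$ be small at a very general $x$. The
sections defining $B_x(2K)$ vanish to order greater than $mK$ along
$C$. So they vanish on every curve which is small at a point of $C$.
Hence

\begin{quote}
$(*)$ the closure of the union of the curves which are small at points
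of $C$ contains no irreducible surface containing $C$.
\end{quote}

In particular $C$ is the only small curve at all but finitely many of
its points. It is then small at a smooth point, so $L\cdot C<K$.

We conclude that $X$ is covered by an irreducible family of curves of
degree less than $K$. Let $B$ be its closure in the Chow variety and
$u:\mathcal{C}\to X$ the map from the incidence variety. An irreducible
member is small at each of its points. By $(*)$ only one member passes
through a general point, so $u$ is birational.

If a very general member $C$ passed through a point $p$ where $u^{-1}$
is not defined, then $u^{-1}(p)$ would be connected and of positive
dimension. The members through $p$ would sweep out a surface containing
$C$, contrary to $(*)$. So $u$ is an isomorphism near $C$, and $[C]$ is
an elliptic class. \qed

\subsection{Pencils.}

\begin{lem}\label{pencil}
If $X$ has a surjective morphism to $\bP^1$, then every cubic patch
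contains a rational class.
\end{lem}

\pf Let $\pi:X\to\bP^1$ have connected fibers. Its general fiber $S$ is
a K3 or abelian surface. Suppose that the patch $U$ has no rational
class.

Put $q(x)=x^2S$, so that $(x+sS)^3=x^3+3sq(x)$. Solving for $s$ shows
that rational points are dense in the part of the cubic where $q\ne0$.
Hence $q=0$ on $U$. The form $q$ is induced from the intersection form
on the N\'eron-Severi lattice $\Lambda$ of the generic fiber $X_\eta$.
As $U$ has no rational class, $\Lambda$ is anisotropic of rank at
least~2. So $q$ is irreducible over $\bQ$, and
\[
x^3=\ell(x)q(x)
\]
for a rational linear form $\ell$. The cubic form is nondegenerate by
the Hodge index theorem. So the radical of $q$ is $\bR S$, and
$\Pi=\ker\ell$ maps isomorphically to
$N^1(X/\bP^1)=\Lambda_\bR$.

Let $P\subset\Lambda_\bR$ be the positive cone. We use the cone theorem
for $X_\eta$ (\cite[\S2]{kawamata}; see \cite{blvl} for K3 surfaces over
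nonclosed fields). It gives a subgroup $\Gamma$ of finite index in
$O(\Lambda)$ preserving $P$, and a $\Gamma$-invariant arrangement of
hyperplanes, possibly empty. The ample cone of $X_\eta$ is a chamber of
this arrangement in $P$, and its stabilizer in $\Gamma$ is induced by
automorphisms of $X_\eta$.

Since $\Gamma$ is a lattice in $O(\Lambda_\bR)$, each orbit in $P$
accumulates projectively at every boundary ray. The image of the ample
cone of $X$ contains all points of $P$ near the image of a point of
$U$. So every point of $P$ has a $\Gamma$-translate which is
$\pi$-ample. Therefore no hyperplane of the arrangement meets $P$, and
$\Gamma$ is induced by birational automorphisms of $X$ over $\bP^1$.
The translates of the $\pi$-ample cone are open, are equal or disjoint,
and cover $P$. So they all equal $P$, and these automorphisms are
biregular.

They preserve $S$ and $\Pi$, and fix no nonzero vector or linear form
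on $\Pi$. Hence $\Pi=c_2^\perp$. The boundary rays of $P\subset\Pi$ are
limits of translates of the ray of $A$, so $P$ is a cubic patch. By
Lemma~\ref{flat} it defines a genus one fibration $h:X\to B$. The map
$(h,\pi):X\to B\times\bP^1$ is finite, as $P$ is $\pi$-ample.

The ramification divisor $R$ of $(h,\pi)$ is invariant under our
automorphisms. Its class is thus a multiple of $S$, so
$R=\sum(m_i-1)S_i$, where the $m_iS_i$ are the multiple fibers of
$\pi$. Then $S\to B$ is \'etale in codimension~1, so $K_B$ is torsion.
By the Hurwitz formula, the subsheaf
$\pi^*\Omega^1_{\bP^1}(R)\subset\Omega^1_X$ is a torsion line bundle.
A finite \'etale cover of $X$ therefore has a nonzero holomorphic
1-form. This form is parallel for a Ricci-flat metric, so it has no
zeros and $e(X)=0$, a contradiction. \qed

\subsection{Proofs of the theorems.}

\noindent{\em Proof of Proposition~\ref{cone}.\/} Let $\cK$ be the cone
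of classes which are nonnegative on all birational rays and elliptic
classes. It contains $\nef(X)$. If it is larger, then
\[
U=\partial\nef(X)\cap\mathrm{int}\,\cK
\]
is nonempty. No class of $U$ vanishes on a birational ray or on an
elliptic class. In particular $U$ contains no big class, so $D^3=0$ on
$U$. The cubic form is nondegenerate in at least three variables, so it
has no repeated factor. After shrinking, $U$ is therefore a cubic
patch.

By Lemma~\ref{flat}, $c_2$ does not vanish identically on $U$. So we
may shrink $U$ until $c_2>0$ on it. Then $U$ contains no rational
class, by the paragraph before Lemma~\ref{flat}. By Lemma~\ref{pencil},
$X$ has no surjective morphism to $\bP^1$. Moreover no open subset of
$U$ lies in a rational hyperplane. By Baire's theorem some $D\in U$
lies on no rational hyperplane.

Take $L_i$ as in Lemma~\ref{approx}. Then
$c_2\cdot L_i\asymp t_i\asymp L_i^3$. By Lemma~\ref{okounkov} there is
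a $K$ with $\epsilon(L_i,x)<K$ for all $i$ and $x$. By
Lemma~\ref{seshadri}, for large $i$ there are elliptic classes $f_i$
with $L_i\cdot f_i<K$.

But $D$ is interior to $\cK$. So there is an $\eta>0$ with
$L_i/t_i-\eta A\in\cK$ for large $i$, and then
\[
L_i\cdot f_i\ge\eta t_i\,A\cdot f_i\ge\eta t_i\to\infty.
\]
This is a contradiction. \qed

\noindent{\em Proof of Theorem~\ref{main} and
Corollary~\ref{rational}.\/} BPS classes are effective. The opposite
inclusion in the theorem follows from Propositions~\ref{cone},
\ref{birat}(i) and~\ref{elliptic}. The first assertion of the corollary
then follows by deformation invariance. For the second, birational rays
are spanned by rational curves. An elliptic class is a BPS class, so by
(\ref{cover}) it is a sum of classes of rational curves. Now apply
Proposition~\ref{cone} to $X$ itself. \qed

\noindent{\em Proof of Theorem~\ref{movable}.\/} A class in the
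interior of the movable cone becomes nef after finitely many flops. By
(b) and Proposition~\ref{birat}(ii), it is negative on only finitely
many BPS classes.

Conversely, suppose that $D$ is negative on only finitely many BPS
classes and is not nef. By Propositions~\ref{birat}(iii)
and~\ref{elliptic}, it is nonnegative on divisorial rays and on
elliptic classes. By Proposition~\ref{cone} it is negative on a
flopping ray. After flopping that ray the hypotheses still hold, and by
(b) and Proposition~\ref{birat}(i) the number of $D$-negative BPS
classes has dropped. So $D$ becomes nef after finitely many flops, and
it lies in the closed movable cone. \qed

\bigskip\noindent{\bf Remarks.}

\smallskip\noindent(i) The hypothesis $e(X)\ne0$ cannot simply be
omitted. Igusa's free quotient of an abelian threefold is Calabi-Yau,
has $b_2=3$, and contains no rational curve.

\smallskip\noindent(ii) The hypothesis $b_2\ge3$ was used only to
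arrange that $D^2\ne0$ on $U$. So Theorem~\ref{main} also holds for
$b_2=2$ if no nonzero nef class has square zero.

\smallskip\noindent(iii) Our method says nothing when $b_2=1$. In that
case the statement would be that some $n_\b$ is nonzero, and we do not
know how to prove it.

\medskip\noindent{\em Question:\/} Does Theorem~\ref{main} hold for
simply connected $X$ with $e(X)=0$?

\section*{Appendix: Exceptional divisors.}

We complete the proof of Proposition~\ref{birat}. Let $E$ be the
exceptional divisor of $g$. It is an integral Gorenstein surface with
$K_E=E|_E$.

Suppose first that $g(E)$ is a point, so that $-K_E$ is ample. A stable
sheaf $F$ supported on $E$ has $\Hom(F(-E),F)=0$ by comparing slopes.
So $F$ and all its infinitesimal deformations are $\cO_E$-modules. For
$\b\in R$ with $E\cdot\b=-d$, the scheme $S(X,\b)$ is thus the moduli
scheme $M_d(E)$ of stable sheaves on $E$ of anticanonical degree $d$
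with $\chi=1$. By (a), $n_\b$ depends only on $E$ and $d$.

\medskip\noindent{\em Normal del Pezzo surfaces.\/} By \cite{hw}, a
normal $E$ has a smooth anticanonical curve, and it either has rational
double points or is a cone over an elliptic curve. A cone has degree at
most~3, since its vertex is a hypersurface singularity.

In each case there is a projective smoothing $V\to T$ of $E=E_0$ over a
curve, with $V$ smooth. For rational double points this holds because
there are no local-to-global obstructions \cite[Proposition~3.1]{hp}.
The cones are weighted hypersurfaces, and we take a general pencil.
After shrinking $T$, choose $G\in|-K_V|$ smooth over $T$.

Blow up $V$ along $G\cap E_t$ and remove the strict transform of $G$.
This gives a smooth family of threefolds with trivial canonical bundle,
in which all compact curves lie on $E_t$. By deformation invariance we
may therefore compute $n_\b$ on a smooth del Pezzo surface $E_t$.

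The space $M_d(E_t)$ is smooth. Its components have dimensions
$\gamma^2+1\equiv d+1\pmod2$, where $\gamma$ is the class on $E_t$, and
it has no odd cohomology \cite{markman}. So
$n_\b=(-1)^{d+1}e(M_d(E_t))$ is nonzero whenever $M_d(E_t)$ is
nonempty. This is the case when $K_E^2$ divides $d$, as we can use line
bundles on smooth curves in $|-jK_{E_t}|$. This proves (i) and (iii).

\medskip\noindent{\em Nonnormal del Pezzo surfaces.\/} The sheaf
$T^1_E$ is a quotient of the negative bundle $\cO_E(E)$. If
$K_E^2\le4$, then $E$ is a weighted complete intersection \cite{reid},
so $T^1_E$ is also a quotient of an ample bundle. Its support is then
finite, and $E$ is normal. So a nonnormal $E$ has $K_E^2\ge5$.

By \cite[Theorem~5.2]{gross} we then have $K_E^2=7$, and $E$ is one of
the surfaces $\bar F_{3,2}$ and $\bar F_{5,1}$. Both are projections of
a smooth scroll $p:\tilde E\to B=\bP^1$. The map
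$\phi:\tilde E\to X$ is an immersion away from a finite set, and
$M_1(E)_{\mathrm{red}}$ consists of $B$ and at most one other point.

Let $N=\phi^*T_X/T_{\tilde E/B}$. There is a finite scheme $Z$ and an
exact sequence
\[
0\to p^*T_B\to N\to K_{\tilde E}\otimes I_Z\to0.
\]
From $\chi(\cO_E)=1$ and $E^3=7$ we get $c_2\cdot E=-2$. Hence
\[
\mathrm{length}(Z)=c_2\cdot E-e(\tilde E)+K_{\tilde E}^2=2.
\]
So $\Omega_{M_1(E)}|_B\simeq R^1p_*N$ has rank~1 and torsion of
length~2.

Locally $M_1(E)$ is the critical scheme of a function \cite{js}. Along
$B$ this function has an isolated line singularity. At a point $b$, the
determinant of its transverse Hessian vanishes to the order $\tau_b$
given by the length of the torsion at $b$. Siersma's formula
\cite{siersma} for the Milnor fiber gives
$\nu(b)=2\tau_b+\sigma_b-1$, where $\sigma_b\ge0$ counts the Morse
points of a generic perturbation. Therefore
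\[
n_\b\ge-e(B)+2\sum\tau_b=2,
\]
which proves (i).

\medskip\noindent{\em Normal conic bundles.\/} Finally, let $E$ be
normal and let $C=g(E)$ be a curve. Since $R^1g_*\cO(-E)=0$, we have
$g_*\cO_E=\cO_C$, so $C$ is smooth. The argument of (\ref{gysin}) gives
$C\simeq\bP^1$. Thus $E$ is a rational surface with rational
singularities, and its fibers $f$ have $E\cdot f=-2$.

Choose a section $\sigma$, and put $\b=\sigma+jf$ and $m=-E\cdot\b$. We
show that $n_\b\ne0$ for $j\gg0$, which proves (iii). Let $H$ be the
pullback of an ample divisor on $Y$, chosen so that $H-E$ is ample, and
put $a=H\cdot\sigma$. We call a sheaf {\em vertical\/} if its support
has finite image under $g$. Let $F\in S(X,\b)$.

Suppose that no curve of $E$ in the support of $F$ dominates $C$. Then
the kernel $K$ and cokernel $Q$ of $F(-E)\to F$ are vertical. They have
the same degree $q$ with respect to $-E$. Since $K(E)$ is a proper
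subsheaf of $F$, we have $\chi(K)\le q$.

We also have $\chi(Q)\ge q/2$. Indeed, a stable quotient of $Q$ of
least slope lies on a fiber and has a section by (\ref{stab}). The
image of this section has $\chi\ge1$ and degree at most~2, so that
slope is at least $1/2$. Thus $m=\chi(K)-\chi(Q)\le q/2$. On the other
hand $\b-[K]$ is effective of $H$-degree $a$, so $m\ge q-a$. It follows
that $m\le a$.

For $m>a$, the cycle of $F$ is therefore a section of $E$ plus vertical
curves. A map $F(-E)\to F$ with vertical image $I$ is zero. For
otherwise $I(E)$ is a nonzero quotient of $F$, so $\chi(I)>1$, contrary
to stability. Hence $F$ is an $\cO_E$-module.

For a subscheme $Z$ of its support, $R^1g_*\cO_Z=0$ and
$\cO_C\to g_*\cO_Z$ has finite cokernel. So $H^1(\cO_Z)=0$, and by (c)
we have $F=\cO_\Gamma$ for a Weil divisor $\Gamma$ on $E$ with
\[
\Gamma\cdot f=1,\qquad\chi(\cO_E(-\Gamma))=0,\qquad K_E\cdot\Gamma=-m.
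\]
Conversely, every effective $\Gamma$ satisfying these conditions gives
a stable sheaf of class $\b$. The first two conditions allow only
finitely many divisor classes modulo $f$, by Riemann-Roch and the
negative definiteness of $f^\perp/f$.

For such a $\Gamma$ and $k\ge0$, the group $H^1(\cO_E(\Gamma+kf))$ is
dual to $H^0(\cO_\Gamma(K_E-kf))$. For $k\gg0$ a section of the latter
sheaf has vertical support, so it is zero as above. Hence for $m\gg0$
all our divisors satisfy
\[
H^1(\cO_E(\Gamma))=0,\qquad H^0(\cO_\Gamma(K_E))=0,\qquad
h^0(\cO_E(\Gamma))=m.
\]
By the second equality, $S(X,\b)$ is a union of components of the
Hilbert scheme of $E$. By the first and third, the map
$\Gamma\mapsto\cO_E(-\Gamma)$ to the moduli space of simple sheaves on
$E$ is smooth with fibers $\bP^{m-1}$. The image points are isolated,
since the class group of $E$ is countable. By (a), $n_\b$ is
$(-1)^{m-1}m$ times a positive integer. \qed

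\end{document}
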